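\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks*}{Remarks}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\Sb}{{\bm{S}}}
\newcommand{\eb}{{\bm{\eta}}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eu}{\mathrm{e}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Growth of Sobolev Norms for Half-Wave Maps]{The Optimal Growth of Sobolev Norms\\ for the Half-Wave Maps Equation}
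\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast the Sobolev norms can grow for the half-wave maps equation
$$
\pt_t \vec S=\vec S\wedge|\nabla|\vec S,\qquad \vec S:\R\times\T\to\Ss^2 .
$$
Every smooth solution satisfies $\log\|\vec S(t)\|_{H^s}=O(|t|^\delta)$ for all $s$ and all $\delta>0$. This bound is optimal: if $\omega$ is any function with $\log\omega(t)=O(t^\delta)$ for all $\delta>0$, then a generic smooth solution outgrows $\omega$ along a sequence of times, in every $H^s$ with $s>1/2$. For data in $H^r$, $r\geq10$, the growth is stretched exponential, with an exponent of order $1/r$. We prove the same results for the target $\HH^2$ (hyperbolic plane) and for the cubic Szeg\H{o} equation.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

In a completely integrable spin system such as the classical Heisenberg ferromagnet, the conservation laws keep all Sobolev norms of a smooth solution bounded. This paper concerns an integrable spin system for which they do not. It is the {\bf half-wave maps equation}
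\be \tag{HWM} \label{eq:hwm}
\pt_t \vec S=\vec S\wedge|\nabla|\vec S
\ee
for a field $\vec S(t,x)\in\Ss^2\subset\R^3$ on the circle $\T=\R/2\pi\mathbb Z$, where $|\nabla|$ multiplies the $n$-th Fourier coefficient by $|n|$. The equation was introduced in \cite{Zh,LS} as a continuum model for Haldane--Shastry spin chains. Its energy $\frac12\int\vec S\cdot|\nabla|\vec S\,dx$ controls the scaling-critical norm $H^{1/2}$.

G\'erard and Lenzmann \cite{GL1} found a Lax pair for \eqref{eq:hwm}. The Lax operator is of Hankel type, and the resulting conservation laws control only critical norms. At the end of \cite{GL1} they proposed to study the dynamics by means of Hankel operators, with the cubic Szeg\H{o} equation as a model. For that equation, G\'erard and Grellier proved that the Sobolev norms of a generic smooth solution grow faster than any power of $t$ along a sequence of times \cite{GG3}, and that they grow at most exponentially \cite{GG1}. To detect and measure such a transfer of energy to high frequencies is a basic problem for Hamiltonian PDEs on compact domains; see \cite{Bo,CKSTT,Ha,Ch}.

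The subsequent work on \eqref{eq:hwm} rests on an explicit formula for the solution. On the real line, it gives global existence for rational data \cite{GL2}; see \cite{TT} for the energy space. On the circle, G\'erard and Lenzmann \cite{GL3} constructed a continuous flow on $H^{1/2}(\T;\Ss^2)$. They showed that its orbits are almost periodic in $H^{1/2}$ and that rational solutions are bounded in every $H^s$. They left open how the $H^s$ norms with $s>1/2$ behave for other data, and even whether these norms stay finite.

Our two main results answer this question for smooth data.

\begin{theorem}[Upper Bound] \label{thm:upper}
Let $\vec S_0\in C^\infty(\T;\Ss^2)$. The solution of \eqref{eq:hwm} with datum $\vec S_0$ is smooth for all times, and for all $s\geq0$ and $\delta>0$ there is a constant $C$ such that
$$
\|\vec S(t)\|_{H^s}\leq C\exp\big(|t|^\delta\big)\quad\mbox{for all $t\in\R$}.
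$$
\end{theorem}

\begin{theorem}[Generic Growth at the Optimal Rate] \label{thm:lower}
Let $\omega:[0,\infty)\to[1,\infty)$ be any function such that $\log\omega(t)=O(t^\delta)$ as $t\to\infty$, for every $\delta>0$. Then there is a dense $G_\delta$ set of data $\vec S_0\in C^\infty(\T;\Ss^2)$ whose solutions satisfy, for every $s>1/2$,
$$
\limsup_{t\to\pm\infty}\frac{\|\vec S(t)\|_{H^s}}{\omega(|t|)}=+\infty
\quad\mbox{and}\quad
\liminf_{t\to\pm\infty}\|\vec S(t)-\vec S_0\|_{H^s}=0 .
$$
\end{theorem}

Both theorems come from quantitative estimates, which also give the following law at finite regularity.

\begin{theorem}[Stretched Exponential Growth] \label{thm:finite}
Let $r\geq10$ be an integer. Every $\vec S_0\in H^r(\T;\Ss^2)$ generates a solution in $C(\R;H^r)$, and
\be \label{eq:main}
\|\vec S(t)\|_{H^{r/2-3}}\leq\exp\big(C(2+|t|)^{4/r}\big),
\ee
where $C$ depends only on $r$ and $\|\vec S_0\|_{H^r}$. For a dense $G_\delta$ set of data in $H^r(\T;\Ss^2)$ and every $s>1/2$,
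$$
\limsup_{t\to\pm\infty}\,\exp\big(-|t|^{1/(100r)}\big)\,\|\vec S(t)\|_{H^s}=+\infty .
$$
\end{theorem}

\begin{remarks*}
1) Theorem \ref{thm:upper} says that $\log\log(3+\|\vec S(t)\|_{H^s})/\log|t|\to0$. Theorem \ref{thm:lower} says that this convergence can be arbitrarily slow. For instance, one may take $\omega(t)=\exp(t^{1/\log\log t})$ for large $t$. The constants $4$ and $1/100$ in Theorem \ref{thm:finite} are not claimed to be sharp.

2) The condition $s>1/2$ is necessary, by conservation of energy. We prove the lower bounds for every H\"older norm $C^\alpha$ with $\alpha>0$. Since the data are dense, the growth occurs arbitrarily close to every constant map and to every traveling solitary wave.

3) In Section \ref{sec:ext} we prove all three theorems for the target $\HH^2$, for which we know of no earlier result on large smooth data; see \cite{Li} for small data in higher dimensions. We also prove them for the cubic Szeg\H{o} equation. This closes the gap between the two results of G\'erard and Grellier quoted above.
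\end{remarks*}

Let us describe the proofs. The explicit formula of \cite{GL3} expresses $\vec S(t)$ through the Toeplitz operator of $\vec S_0$. For the upper bound we also read it backwards, in terms of the Toeplitz operator $T(t)$ of the unknown $\vec S(t)$. On the space $H^{1/4}$ the operator $T(t)$ is not self-adjoint, but its resolvent can be estimated by conserved quantities alone. This limits the frequency up to which the first few Fourier modes of the datum can be carried. The remaining modes are small, and an iteration in the spirit of Lax, Morawetz and Phillips \cite{LMP} gives rapid decay beyond that frequency.

For the lower bound we add to a given rational map a tower of $N$ small solitary waves. They sit at the same point and their widths decrease geometrically, so that the tower has a H\"older norm larger than $\eu^N$. To leading order, the Lax operator acts on the tower as a discrete Laplacian on $N$ sites, one site for each scale. Each eigenvector of this Laplacian has a weight at least of order $N^{-3}$ on the widest scale. As a result, after a time that is polynomial in $N$, the tower dissolves into $N$ waves whose widths are only polynomially small. We then reverse time. That clusters of singular values cause growth was discovered in \cite{GG3}, and the final Baire argument follows \cite{Ha,GG3}. What is new here is a construction in which all losses are polynomial in the size of the cluster.

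\section{Consequences of the Lax Pair Structure} \label{sec:lax}

We write $z=\eu^{\ii x}$ and $L^2=L^2(\T;\C^2)$ with the measure $dx/2\pi$, and we put $\|f\|_{H^s}^2=\sum(1+|n|)^{2s}|\widehat f_n|^2$. Let $\Pi$ be the projection onto the frequencies $n\geq0$, and let $\Pi_-=1-\Pi$, $L^2_+=\Pi L^2$, $H^s_+=\Pi H^s$. On $L^2_+$ we have the shift $Zf=zf$ and its adjoint $Z^*f=\Pi(\bar zf)$. Norms without subscript refer to $L^2$. Matrix functions are identified with multiplication operators, and vectors $e\in\C^2$ with constant functions.

\subsection{Local Solutions}
We carry along a sign $\kappa$ and the matrix $\eb=\diag(1,\kappa)$. For the sphere $\kappa=1$; the value $\kappa=-1$ is needed in Section \ref{sec:ext}. With the Pauli matrices $\bm\sigma$ and $\Sb=\vec S\cdot\bm\sigma$, equation \eqref{eq:hwm} becomes
\be \label{eq:matrix}
\pt_t\Sb=-\frac\ii2[\Sb,|\nabla|\Sb],\qquad \Sb^2=1,\qquad \Sb^*=\eb\Sb\eb .
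\ee
In a stereographic coordinate $R\in\C$ we have $\Sb=\bm s(R)$, where
\be \label{eq:chart}
\bm s(R)=\frac1{1+\kappa|R|^2}\begin{pmatrix}1-\kappa|R|^2&2\kappa\bar R\\2R&\kappa|R|^2-1\end{pmatrix}=F\sigma_3F^{-1},
\quad F=\begin{pmatrix}1&-\kappa\bar R\\R&1\end{pmatrix}.
\ee
The local theory is known for the sphere \cite{GL3}. We give a short proof that covers both signs.

\begin{lemma} \label{lem:local}
Let $r\geq2$ be an integer. Each datum in $H^r$ has a unique maximal solution $\vec S\in C(I;H^r)$. On compact subintervals of $I$ it depends continuously on the datum. Its $H^2$ norm is unbounded near any finite endpoint of $I$.
\end{lemma}

\begin{proof}
A loop that is bounded in $H^2$ has bounded length, so it misses a spherical cap of a definite size. After a rotation it equals $\bm s(R)$ with $R$ bounded in $H^2$. Multiplying \eqref{eq:matrix} by the row $(-R,1)$ on the left and by the column $(1,R)^T$ on the right, we obtain the equivalent equation
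$$
\pt_tR=\ii|\nabla|R-\ii\kappa\big(|\nabla|(R^2g)-2R|\nabla|(Rg)+R^2|\nabla|g\big),\qquad g=\frac{\bar R}{1+\kappa|R|^2}.
$$
The bracket is a trilinear multiplier in $(R,R,g)$ with symbol $|a+b+c|-|a+c|-|b+c|+|c|$, whose modulus is at most $2\min(|a|,|b|)$. By Young's inequality and Moser's estimate for $g$, the bracket is locally Lipschitz on $H^r$, and its $H^r$ norm is at most $C(\|R\|_{H^2})\|R\|_{H^r}$. Picard iteration and Gronwall's lemma give the claims.
\end{proof}

\subsection{The Propagator}
With $\Sb$ we associate the Toeplitz operator $T=\Pi\Sb\Pi$ on $L^2_+$, the Hankel operators $\Gamma=\Pi\Sb\Pi_-$ and $\widetilde\Gamma=\Pi_-\Sb\Pi=\eb\Gamma^*\eb$, and
\be \label{eq:LK}
L=[\Pi,\Sb]=\Gamma-\widetilde\Gamma,\qquad K=\Gamma\widetilde\Gamma=1-T^2=-L^2|_{L^2_+}.
\ee
Up to a constant factor and the convention for the zero mode, $L$ is the Lax operator of \cite{GL1}. Its partner is
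$$
B=-\frac\ii2\big(\Sb\circ|\nabla|+|\nabla|\circ\Sb\big)+\frac\ii2(|\nabla|\Sb).
$$
A subscript $0$ refers to the datum. For the sphere, the next lemma is essentially contained in \cite{GL1,GL3}.

\begin{lemma} \label{lem:U}
Let $\vec S\in C(I;H^r)$ be a solution, with $r\geq10$. The equation $\pt_tf=B(t)f$ has a bounded invertible propagator $\UU=\UU(t)$ on $L^2$, with $\UU(0)=1$. It commutes with $\Pi$, fixes the constants and preserves the mean. Moreover,
\be \label{eq:U1}
\UU^*\eb\,\UU=\eb,\qquad \Sb(t)\,\UU=\UU\,\Sb_0,
\ee
and on $L^2_+$ we have
\be \label{eq:U2}
\Sigma:=\UU^{-1}Z^*\UU=\eu^{-\ii tT_0}Z^*,\qquad \UU(z^ne)=\big(Z\eu^{-\ii tT(t)}\big)^ne\quad(n\geq0,\ e\in\C^2).
\ee
\end{lemma}

\begin{proof}
Locally in time we use \eqref{eq:chart}. The substitution $f=Fh$ turns the equation into $\pt_th=-\ii\sigma_3|\nabla|h+A(t)h$, where $A(t)$ is bounded on $L^2$ and $H^1$ and is continuous in $t$. So the propagator exists on both spaces, and we may differentiate on $H^1$.

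The block of $B$ that maps frequency $n$ to frequency $m$ is $-\frac\ii2(|m|+|n|-|m-n|)\widehat\Sb_{m-n}$. It vanishes when $mn\leq0$, which gives the statements on $\Pi$, constants and the mean. The operator $\eb B$ is skew-symmetric, and $\Sb^2=1$ gives $[B,\Sb]=\frac\ii2[(|\nabla|\Sb),\Sb]=\pt_t\Sb$. This proves \eqref{eq:U1}. In particular $T(t)\,\UU=\UU T_0$.

For $m,n\geq0$ the block equals $-\ii\min(m,n)\widehat\Sb_{m-n}$, so that $[Z,B]=\ii ZT$. Hence $Z_t=\UU^{-1}Z\UU$ solves $\pt_tZ_t=\ii Z_tT_0$, that is, $Z_t=Z\eu^{\ii tT_0}$. Applying $X\mapsto\eb X^*\eb$ gives the formula for $\Sigma$. We also get $\UU Z=Z\UU\eu^{-\ii tT_0}=Z\eu^{-\ii tT(t)}\UU$, and the last formula follows by iteration.
\end{proof}

Since $\Sb(t)e=\UU\Sb_0e$, we recover the explicit formula of \cite{GL3} in the form
\be \label{eq:explicit}
Z^{*m}\Pi\Sb(t)e=\UU\,\Sigma^m\Pi\Sb_0e,\qquad \widehat\Sb_m(t)e=\mbox{the mean of }\Sigma^m\Pi\Sb_0e\qquad(m\geq0).
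\ee

For the sphere, $\UU$ is unitary, $T$ is self-adjoint and $L$ is skew-adjoint. Sections \ref{sec:upper} and \ref{sec:lower} use only the following weaker facts: $L_0$ is similar to a normal operator, and there is $C_0\geq1$ such that, for all $t\in I$,
\be \label{eq:P}
\begin{gathered}
\|\Sb(t)\|_{L^\infty}\leq C_0,\qquad \|\UU(t)^{\pm1}\|\leq C_0,\\
\spec T_0\subset[-C_0,C_0],\qquad \|f(T_0)\|\leq C_0\max_{\spec T_0}|f| .
\end{gathered}
\ee
In particular, $\|\Sigma^m\|\leq C_0^2$ for all $m\geq0$.

\subsection{Rational Maps}
We need Kronecker's theorem with the exact value of the rank.

\begin{lemma} \label{lem:rank}
Let $\Sb=\bm s(R)$, where $R$ is a rational function of $z$ of degree $d$ with no poles on $\T$. Then $\KK=\ran\Gamma$ has dimension $d$. It is invariant under $T$ and $Z^*$, and it contains $Z^*\Pi\Sb e=\Gamma(\bar ze)$.
\end{lemma}

\begin{proof}
The invariance follows from $T\Gamma=-\Gamma\Pi_-\Sb\Pi_-$ and $Z^*\Gamma=\Gamma\bar z\Pi_-$. Write $R=p_2/p_1$ with coprime polynomials. The polynomial matrix
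$$
F=\begin{pmatrix}p_1&-\kappa z^d\bar p_2\\p_2&z^d\bar p_1\end{pmatrix}
$$
satisfies $\Sb F=F\sigma_3$ on $\T$, so $FL^2_+\subset\ker\widetilde\Gamma$. Conversely, suppose that $f=Fh$ and $\Sb f$ lie in $L^2_+$. Considering $f\pm\Sb f$, we see that $h_j$ times the $j$-th column of $F$ lies in $L^2_+$. The entries of each column are coprime, so $h\in L^2_+$ by B\'ezout's identity. Finally, $\det F=z^d(|p_1|^2+\kappa|p_2|^2)$ has winding number $d$, so $FL^2_+$ has codimension $d$ in $L^2_+$. Thus $\widetilde\Gamma$ and $\Gamma$ have rank $d$.
\end{proof}

\section{Proof of the Upper Bound} \label{sec:upper}

Let $r\geq10$, let $\vec S\in C(I;H^r)$ be a maximal solution, fix $t\in I$ and put $\tau=2+|t|$. In this section, constants depend only on $r$ and $\|\vec S_0\|_{H^r}$. Singular values are denoted by $s_1\geq s_2\geq\dots$.

\subsection{The Toeplitz Operator on $H^{1/4}$}

\begin{lemma} \label{lem:group}
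The norm of $\eu^{-\ii tT(t)}$ on $H^{1/4}_+$ is at most $M:=\exp(C\tau^{1/r}\log\tau)$.
\end{lemma}

\begin{proof}
We first estimate the singular values of $K=K(t)$ on $H^{1/4}_+$. Truncating the Fourier series of $\Sb_0$ shows that $s_n(\Gamma_0)\leq Cn^{1-r}$ on $L^2$. By Lemma \ref{lem:U} and \eqref{eq:P}, the same bound holds for $\Gamma(t)$ and $\widetilde\Gamma(t)$, and hence for each of their scalar entries $\Gamma'$. By the theorem of Adamyan, Arov and Krein \cite[Chapter 4]{Pe}, there is a {\em Hankel} operator $\Gamma''$ of rank at most $n$ with $\|\Gamma'-\Gamma''\|=s_{n+1}(\Gamma')$. Since also $s_{j+n}(\Gamma'-\Gamma'')\leq s_j(\Gamma')$, the Hilbert--Schmidt norm of $\Gamma'-\Gamma''$ on $L^2$ is at most $Cn^{3/2-r}$. Now every Hankel matrix $(c_{j+k})_{j,k\geq0}$ satisfies
$$
\sum_{j,k}|c_{j+k}|^2\Big(\frac{1+j}{1+k}\Big)^{1/2}\leq2\sum_l(1+l)|c_l|^2=2\sum_{j,k}|c_{j+k}|^2 .
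$$
So its Hilbert--Schmidt norm on $H^{1/4}$ is controlled by that on $L^2$. It follows that $s_n(\Gamma')\leq Cn^{3/2-r}$ on $H^{1/4}$, and therefore
\be \label{eq:sn}
s_n(K)\leq Cn^{3-2r}\leq Cn^{-r}\quad\mbox{on $H^{1/4}_+$}.
\ee
By Weyl's inequality, the eigenvalues $\mu_n$ of $K$ on this space, ordered by decreasing modulus, also satisfy $|\mu_n|\leq Cn^{-r}$. They are eigenvalues on $L^2_+$, so $\mu_n=1-v_n^2$ with $v_n\in[-C_0,C_0]$.

The bound on $\Gamma(t)$ also shows that $\Sb(t)$ is bounded in $H^{1/2}\cap L^\infty$. By the fractional Leibniz rule and the embeddings $H^{1/2}\subset W^{1/4,4}$ and $H^{1/4}\subset L^4$, the operator $T=T(t)$ has norm at most $C$ on $H^{1/4}_+$. For $\zeta\notin[-C_0,C_0]$ and $\mu=1-\zeta^2$ we thus have, on $H^{1/4}_+$,
$$
(\zeta-T)^{-1}=-\mu^{-1}(\zeta+T)(1-K/\mu)^{-1}.
$$
Let $\zeta$ have distance $1/\tau$ from $[-C_0,C_0]$. Then $1/\tau\leq|\mu|\leq C$ and
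$$
|1-\mu_n/\mu|=|v_n^2-\zeta^2|/|\mu|\geq c\tau^{-2}.
$$
We use this for $n\leq C\tau^{1/r}$. For larger $n$ we use $|\mu_n/\mu|\leq C\tau n^{-r}\leq\frac12$. This gives
$$
|\det(1-K/\mu)|\geq\exp(-C\tau^{1/r}\log\tau),\qquad \prod_n\big(1+s_n(K/\mu)\big)\leq\exp(C\tau^{1/r}).
$$
A trace class operator $A$ satisfies $\|(1-A)^{-1}\|\leq|\det(1-A)|^{-1}\prod(1+s_n(A))$; see \cite[Chapter V, \S5]{GK}. Hence the resolvent of $T$ is at most $\exp(C\tau^{1/r}\log\tau)$ on our contour. Since $|\eu^{-\ii t\zeta}|\leq\eu$ there, Cauchy's formula proves the lemma.
\end{proof}

\subsection{Decay of the Fourier Coefficients}

\begin{proof}[Proof of \eqref{eq:main} and of Theorem \ref{thm:upper}]
{\em Step 1: a first decay estimate.} By the second formula in \eqref{eq:U2} and Lemma \ref{lem:group},
\be \label{eq:low}
\|\UU(z^ke)\|_{H^{1/4}}\leq(2M)^k|e| .
\ee
Hence $\|\Sigma^m(z^ke)\|\leq C_0\|Z^{*m}\UU(z^ke)\|\leq C_0m^{-1/4}(2M)^k|e|$ for $m\geq1$. Splitting $h\in H^{r/2}_+$ at a frequency $n\geq1$, we obtain
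\be \label{eq:first}
\|\Sigma^mh\|\leq C\big(n^{-r/2}+m^{-1/4}(2M)^n\big)\|h\|_{H^{r/2}} .
\ee

{\em Step 2: the powers of $\Sigma$ preserve regularity.} Put $\Theta_m=\cos(mt)-\ii\sin(mt)T_0$. These operators are uniformly bounded on $H^{r-1}_+$, and $\Theta_m\Theta_1=\Theta_{m+1}+\sin(mt)\sin(t)K_0$. Moreover,
$$
\eu^{-\ii tT_0}=\Theta_1+K_0\,g(T_0),\qquad g(v)=\frac{\eu^{-\ii tv}-\cos t+\ii v\sin t}{1-v^2}.
$$
The numerator of $g$ vanishes at $\pm1$ and has Lipschitz constant at most $\tau$, so $|g|\leq\tau$ on $\R$. Both $K_0$ and the commutator $[T_0,Z^*]h=-Z^*\Pi\Sb_0\widehat h_0$ are bounded from $L^2_+$ to $H^{r-1}_+$. Hence $A_m=Z^{*m}\Theta_m$ satisfies
\be \label{eq:E}
A_m\Sigma-A_{m+1}=Z^{*m}E_m,\qquad\|E_m\|_{L^2\to H^{r-1}}\leq C\tau .
\ee
Summing up, we get $\Sigma^m=A_m+\sum_{k<m}Z^{*k}E_k\Sigma^{m-1-k}$. The norm of $Z^{*k}:H^{r-1}_+\to H^{r/2}_+$ is at most $(1+k)^{1-r/2}$. Now let $|e|=1$ and
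$$
f=\Pi\Sb_0e,\qquad \beta(m)=\sup_{k\geq m}\|\Sigma^kf\|\leq C,\qquad p=\frac r2-2 .
$$
In the formula for $\Sigma^{2m}f$ we treat $k<m$ and $k\geq m$ separately, and find
\be \label{eq:second}
\|\Sigma^{2m}f\|_{H^{r/2}}\leq C\tau\big(\beta(m)+m^{-p}\big).
\ee

{\em Step 3: iteration.} From \eqref{eq:first} with $h=\Sigma^{2m}f$ and from \eqref{eq:second},
$$
\beta(3m)\leq C\tau\big(n^{-r/2}+m^{-1/4}(2M)^n\big)\big(\beta(m)+m^{-p}\big).
$$
Take $n=\lceil C_1\tau^{2/r}\rceil$ and $m_0=\lceil C_1\tau(2M)^n\rceil^4$ with $C_1$ large. For $m\geq m_0$ we then have
$$
(3m)^p\beta(3m)\leq\tfrac12\big(m^p\beta(m)+1\big).
$$
So $m^p\beta(m)\leq Cm_0^p$ along $m=3^jm_0$. As $\beta$ is bounded and nonincreasing, the same bound holds for all $m\geq1$. By \eqref{eq:explicit}, $|\widehat\Sb_m(t)|\leq C(m_0/m)^p$. Since $\vec S$ is real, this gives $\|\vec S(t)\|_{H^{p-1}}\leq Cm_0^p$. Finally,
$$
\log m_0\leq C\tau^{3/r}\log\tau\leq C\tau^{4/r}.
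$$
This proves \eqref{eq:main} on $I$. Since $p-1\geq2$, Lemma \ref{lem:local} gives $I=\R$. Theorem \ref{thm:upper} follows by taking $r$ large.
\end{proof}

\section{Towers of Solitary Waves and the Lower Bound} \label{sec:lower}

Let $\Phi_t$ denote the flow. The lower bounds rest on the following result.

\begin{proposition} \label{prop:growth}
Let $r\geq10$ and $0<\alpha<1$, and let $\mathcal O\subset H^r(\T;\Ss^2)$ be open and nonempty. For either sign, there are arbitrarily large $t>0$ and smooth data $\vec S^\flat\in\mathcal O$ with
$$
\|\Phi_{\pm t}(\vec S^\flat)\|_{C^\alpha}\geq\exp\big(t^{1/(90r)}\big).
$$
\end{proposition}

Call a loop {\em elementary} if, after a rotation of the target, it equals $\bm s(R_0)$ for a trigonometric polynomial $R_0$ that vanishes at $z=1$. Such loops are dense in $C^\infty$ and in $H^r$. Indeed, a smooth loop $\vec S$ misses the antipodes of points arbitrarily close to $\vec S|_{z=1}$. Take such a point as the origin of the coordinate $R$. Replacing $R$ by $R-R|_{z=1}$ composes the loop with a M\"obius map close to the identity. It remains to approximate by trigonometric polynomials.

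We may therefore assume that $\mathcal O$ contains such a loop $\Sb_0=\bm s(R_0)$. Let $d$ be the degree of $R_0$ as a rational function, and let $L_0$, $\Gamma_0$, $\KK_0$ be the associated objects. For a large integer $N$ we set
\be \label{eq:param}
q=N^{-10},\qquad\lambda=N^{-30},\qquad\eps=N^{-40r}.
\ee
Constants may depend on $R_0$ and $r$, but not on $N$. For operators, $O(\cdot)$ refers to the operator norm.

\subsection{The Tower}
For $1\leq k\leq N$ let $\lambda_k=\lambda q^{k-1}$ and $a_k=(1-\lambda_k)/(1+\lambda_k)$. Let $b_k=1$ for $k<N$ and $b_N=1+2\sqrt q$. (The special value of $b_N$ matters only for the Szeg\H{o} equation.) Define
$$
\varphi_k=\frac{\sqrt{b_k(1-a_k^2)}}{1-a_kz},\qquad w=\sum_{k=1}^N\frac{b_k(1-a_k^2)\,z}{1-a_kz},\qquad \Sb_*=\bm s(R_0+\eps w).
$$
Between $x=0$ and $x=2\lambda_N$, the last term of $w$ changes by $\sqrt2+o(1)$ in modulus. The other terms together change by $O(q)$, and $R_0$ changes by $O(\lambda_N)=o(\eps)$. Hence, for large $N$,
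\be \label{eq:large}
\|\vec S_*\|_{C^\alpha}\geq c\,\eps\lambda_N^{-\alpha}\geq\eu^{2N}.
\ee
Our aim is to find a time, polynomial in $N$, at which the solution with datum $\vec S_*$ lies in $\mathcal O$.

The Gram matrix of the functions $\varphi_k$ is
$$
G_{kl}=\frac{2\sqrt{b_kb_l\lambda_k\lambda_l}}{\lambda_k+\lambda_l},\qquad\mbox{so that}\qquad G=1+2\sqrt q\,\big(\Delta+O(\sqrt q)\big).
$$
Here $\Delta_{kl}=1$ if $|k-l|=1$ or $k=l=N$, and $\Delta_{kl}=0$ otherwise. With $\theta_j=\frac{(2j-1)\pi}{2N+1}$ for $1\leq j\leq N$, the matrix $\Delta$ has the eigenvalues $2\cos\theta_j$ and the unit eigenvectors $\frac2{\sqrt{2N+1}}(\sin k\theta_j)_k$. Its spectral gaps are at least $cN^{-2}$, so the unit eigenvectors $y_j$ of $G$ differ from these by $O(N^{-3})$. The numbers $\sin^2\theta_j$ are a permutation of the numbers $\sin^2\frac{j\pi}{2N+1}$. Thus the eigenvalues $\gamma_j=1+O(\sqrt q)$ of $G$ and the first components $y_j(1)$ satisfy, for $j\neq l$,
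\be \label{eq:G}
|\gamma_j-\gamma_l|\geq cN^{-7},\qquad|y_j(1)|^2\geq cN^{-3},\qquad\big||y_j(1)|^2-|y_l(1)|^2\big|\geq cN^{-3}.
\ee

\subsection{The Spectrum of the Lax Operator} \label{sub:spec}
From now on, $T$, $\Gamma$, $L$, $K$ and $\KK$ refer to $\Sb_*$. By Lemma \ref{lem:rank}, $\dim\KK_0=d$ and $\dim\KK\leq d+N$.

We have $|w|\leq CN$. Since $|1-z|\leq2|1-a_kz|$, we also have $|R_0w|\leq C|(1-z)w|\leq C\lambda$. Taylor's formula gives, in $L^\infty$,
$$
\Sb_*=\Sb_0+2\eps\begin{pmatrix}0&\kappa\bar w\\w&0\end{pmatrix}+O(\eps\lambda).
$$
Let $e_1,e_2$ be the standard basis of $\C^2$, and define $J,J_-:\C^N\to L^2$ by
$$
Jy=\sum_ky(k)\,\varphi_k(z)e_2,\qquad J_-y=\sum_ky(k)\,\bar z\varphi_k(\bar z)e_1 .
$$
Then $J^*J=J_-^*J_-=G$ and $Z^*J=J\diag(a_k)$. From $\widehat w_{n+1}=\sum_kb_k(1-a_k^2)a_k^n$ we get
\be \label{eq:Lexp}
L=L_0+2\eps L_1+O(\eps\lambda),\qquad L_1=JJ_-^*-\kappa J_-J^* .
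\ee

Let $P_0$ and $P$ be the Riesz projections of $L_0$ and $L$ for a fixed closed disc centered at $0$ that contains no nonzero eigenvalue of $L_0$. Put $Q_0=1-P_0$ and $Q=1-P$. These projections commute with $\Pi$, because $L_0$ and $L$ anticommute with $2\Pi-1$. We have $Q=Q_0+O(\eps)$. As $L_0$ is similar to a normal operator, $L_0P_0=0$ and $\ran Q_0=\ran L_0$. So $PL_0P=(P-P_0)L_0(P-P_0)=O(\eps^2)$, and
\be \label{eq:LP}
LP=PLP=2\eps\big(P_0L_1P_0+O(\lambda)\big).
\ee
The ranges of $Q_0$ and $Q_0^*$ are fixed finite-dimensional spaces of smooth functions, and $|\langle h,\varphi_k\rangle|\leq C\sqrt{\lambda_k}\sum_n|\widehat h_n|$. Therefore
$$
Q_0J=O(\sqrt\lambda),\qquad J^*Q_0=O(\sqrt\lambda),\qquad J^*P_0J=G+O(\lambda),
$$
and the same holds for $J_-$.

We now restrict all projections to $L^2_+$. Then $\ran Q_0=\KK_0$, and $Q$ is a spectral projection of $K$, hence of $T$, onto a $d$-dimensional subspace of $\KK$. Set
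$$
X=P_0J,\qquad Y=(J^*P_0J)^{-1}J^*P_0 .
$$
These operators are uniformly bounded, and $YX=1$. Squaring \eqref{eq:LP} and using \eqref{eq:LK}, we find
$$
KP=4\kappa\eps^2\big(XG^2Y+O(\lambda)\big).
$$
The resolvent of $XG^2Y$ is $X(\zeta-G^2)^{-1}Y+\zeta^{-1}(1-XY)$. Its norm is at most $C$ divided by the distance from $\zeta$ to $\{0,\gamma_1^2,\dots,\gamma_N^2\}$. By \eqref{eq:G}, we may integrate over circles of radius $cN^{-7}$ around the points $\gamma_j^2$. This yields $N$ simple eigenvalues $\mu_j$ of $KP$, with right eigenvectors $\psi_j$ and left eigenvectors (linear functionals) $\psi_j'$, such that $\psi_j'\psi_l=\delta_{jl}$ and
\be \label{eq:eigen}
\mu_j=4\kappa\eps^2\big(\gamma_j^2+O(\lambda)\big),\quad\psi_j=Xy_j+O(N^7\lambda),\quad\psi_j'=y_j^*Y+O(N^7\lambda).
\ee
The $\psi_j$ lie in $\ran P\cap\ran K$. Counting dimensions, we conclude that
\be \label{eq:split}
\KK=\ran Q\oplus\operatorname{span}\{\psi_1,\dots,\psi_N\}.
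\ee
By \eqref{eq:eigen}, this identifies $\KK$ with $\ran Q\oplus\C^N$, with uniformly equivalent norms.

Next we compute $Z^*$ in this decomposition. Since $\KK_0$ is invariant under $Z^*$, we have $P_0Z^*Q_0=0$. Consequently
\be \label{eq:tri}
(1-Q)Z^*Q=O(\eps),\qquad YZ^*X=\diag(a_k).
\ee
Moreover $\|(1-z)\varphi_k\|\leq C\sqrt{\lambda_k}$, so both $(Z^*-1)X$ and $Y(Z^*-1)$ are $O(\sqrt\lambda)$. The numbers $m_{jl}=\psi_j'Z^*\psi_l$ therefore satisfy
$$
m_{jl}-\delta_{jl}=\psi_j'(Z^*-1)\psi_l=-y_j^*\diag(1-a_k)\,y_l+O(N^7\lambda^{3/2}).
$$
Here $N^7\lambda^{3/2}=N^{-8}\lambda$, while $0<1-a_k\leq2\lambda$ and $1-a_1\geq\lambda$. By \eqref{eq:G},
\be \label{eq:m}
|m_{jl}-\delta_{jl}|\leq C\lambda,\qquad|m_{jj}|\leq1-cN^{-3}\lambda .
\ee
The last inequality is the main point. The narrowest scale $\lambda_N$ does not appear in it.

\subsection{The Choice of the Time} \label{sub:time}
Fix a small $\nu>0$, independent of $N$. By Dirichlet's approximation theorem there is $\ell_0=\ell_0(\nu,d)$ with the following property: for every $t_0>0$ there is $\ell\in\{1,\dots,\ell_0\}$ such that $|\eu^{\ii\ell t_0v}-1|\leq\nu$ for each of the at most $d$ eigenvalues $v$ of $T$ on $\ran Q$. We take
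$$
t_0=2\pi\Big\lfloor\frac1{100\,\ell_0\,\eps^2}\Big\rfloor,\qquad t=\pm\ell t_0,\qquad\Sigma=\eu^{-\ii tT}Z^* .
$$
By \eqref{eq:P}, $\eu^{-\ii tT}Q=Q+O(\nu)$. Together with \eqref{eq:tri}, this gives
\be \label{eq:A}
\Sigma\KK\subset\KK,\quad\sup_m\|\Sigma^m\|\leq C,\quad Q\Sigma Q=Z^*Q_0+O(\nu+\eps),\quad(1-Q)\Sigma Q=O(\eps).
\ee

Since $T$ commutes with $KP$, we have $\psi_j'T=v_j\psi_j'$ with real $v_j=\pm\sqrt{1-\mu_j}$. As $t\in2\pi\mathbb Z$,
$$
\omega_j:=\eu^{-\ii tv_j}=\exp\Big(\pm2\ii|t|\eps^2\big(\gamma_j^2+O(\lambda)\big)\Big),\qquad\frac{\pi}{100\,\ell_0}\leq|t|\eps^2\leq\frac{2\pi}{100}.
$$
The sign may depend on $j$, but in all cases \eqref{eq:G} separates the $\omega_j$. Write $\psi_j'\Sigma\psi_l=\omega_j\delta_{jl}+E_{jl}$. The left side equals $\omega_jm_{jl}$, so \eqref{eq:m} gives
\be \label{eq:B}
|\omega_j-\omega_l|\geq c_\nu N^{-7}\ \ (j\neq l),\qquad|E_{jl}|\leq CN^7\lambda,\qquad|\omega_j+E_{jj}|\leq1-cN^{-3}\lambda .
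\ee
(The factor $N^7$ in the second bound is not needed until Section \ref{sec:ext}.)

Finally, for $|e|=1$ let $f=\Sigma\Pi\Sb_*e=\eu^{-\ii tT}\Gamma(\bar ze)$ and $f_0=Z^*\Pi\Sb_0e=\Gamma_0(\bar ze)$. Since $\Gamma=\Gamma_0+O(\eps)$,
\be \label{eq:C}
f\in\KK,\qquad f_0\in\KK_0,\qquad f=f_0+O(\nu+\eps),\qquad(1-Q)f=O(\eps).
\ee
Apart from $c_\nu$, the constants in \eqref{eq:A}--\eqref{eq:C} do not depend on $\nu$.

\subsection{The Tower Dissolves}

\begin{lemma} \label{lem:dissolve}
Assume \eqref{eq:split} and \eqref{eq:A}--\eqref{eq:C}. If $\nu$ is small enough, then, with $C$ independent of $\nu$,
$$
\limsup_{N\to\infty}\ \sum_{m\geq0}(1+m)^{2r}\,\|\Sigma^mf-Z^{*m}f_0\|^2\leq C\nu^2 .
$$
\end{lemma}

\begin{proof}
The operator $Z^*Q_0$ has spectral radius less than $1$, because $Z^{*m}\to0$ on the finite-dimensional invariant space $\KK_0$. So there is $\rho<1$ such that, for small $\nu$ and large $N$,
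\be \label{eq:back}
\|(Q\Sigma Q)^m\|\leq C\rho^m,\qquad\|(Q\Sigma Q)^m-(Z^*Q_0)^m\|\leq C(\nu+\eps)\rho^m .
\ee
By \eqref{eq:A} we have, uniformly in $m$,
$$
\Sigma^mQ-(Q\Sigma Q)^mQ=\sum_{k<m}\Sigma^{m-1-k}(1-Q)\Sigma Q\,(Q\Sigma Q)^k=O(\eps).
$$
With \eqref{eq:C} we obtain
$$
\|\Sigma^mf-Z^{*m}f_0\|\leq C\nu\rho^m+C\eps .
$$
As $\eps^2N^{35(2r+1)}\to0$, this takes care of the terms with $m\leq N^{35}$.

For the remaining terms we bound the resolvent of $\Sigma$ on $\KK$ for $|\zeta|\geq1-N^{-34}$. By \eqref{eq:back}, the block $\zeta-Q\Sigma Q$ has a uniformly bounded inverse. Its Schur complement in the decomposition \eqref{eq:split} is the $N\times N$ matrix
$$
D=\zeta-\diag(\omega_j)-E+O(\eps).
$$
We absorb the last term into $E$, which preserves \eqref{eq:B}. We claim that $\|Dy\|_{\ell^\infty}\geq\lambda^2\|y\|_{\ell^\infty}$ for large $N$. If not, there are $y$ and $j$ with $\|y\|_{\ell^\infty}=y(j)=1$ and $\|Dy\|_{\ell^\infty}<\lambda^2$. Row $j$ gives $|\zeta-\omega_j|\leq CN^8\lambda$. Hence $|\zeta-\omega_l|\geq\frac12c_\nu N^{-7}$ for $l\neq j$, and row $l$ gives $|y(l)|\leq C_\nu N^{15}\lambda$. Going back to row $j$, we find $|\zeta-\omega_j-E_{jj}|\leq C_\nu N^{23}\lambda^2$. Therefore
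$$
|\zeta|\leq1-cN^{-33}+C_\nu N^{-37},
$$
which is a contradiction.

It follows that the resolvent on $\KK$ has norm at most $CN^{61}$ in this region. By Cauchy's formula, $\|\Sigma^mf\|\leq CN^{61}\exp(-mN^{-34})$. So the terms with $m>N^{35}$ contribute $o(1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Let $\vec S^\flat=\Phi_t(\vec S_*)$, with $t$ as in Section \ref{sub:time}. This loop is smooth by Theorem \ref{thm:upper}. By \eqref{eq:explicit}, $\widehat{\Sb^\flat}_{m+1}e$ is the mean of $\Sigma^mf$, while $(\widehat{\Sb_0})_{m+1}e$ is the mean of $Z^{*m}f_0$. The mean of $\Sb^\flat$ equals that of $\Sb_*$, which differs from that of $\Sb_0$ by $O(\eps N)$. Lemma \ref{lem:dissolve} gives
$$
\|\vec S^\flat-\vec S_0\|_{H^r}\leq C\nu+o(1).
$$
So $\vec S^\flat\in\mathcal O$ if we choose first $\nu$ small and then $N$ large. On the other hand, $\Phi_{-t}(\vec S^\flat)=\vec S_*$ satisfies \eqref{eq:large}. The sign of $t$ is at our disposal, $|t|\leq N^{80r}$, and $|t|\to\infty$ as $N\to\infty$.
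\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:lower} and \ref{thm:finite}]
The space $C^\infty(\T;\Ss^2)$ is a Baire space. For $k\geq2$ and each sign, consider its subsets
\begin{align*}
\mathcal G_k^\pm&=\{\vec S_0:\ \|\Phi_{\pm t}(\vec S_0)\|_{C^{1/k}}>k\,\omega(t)\mbox{ for some $t>k$}\},\\
\mathcal R_k^\pm&=\{\vec S_0:\ \|\Phi_{\pm t}(\vec S_0)-\vec S_0\|_{H^k}<1/k\mbox{ for some $t>k$}\}.
\end{align*}
They are open by Lemma \ref{lem:local}. Every nonempty open subset of $C^\infty(\T;\Ss^2)$ contains all smooth elements of some $H^r$ ball, and $k\,\omega(t)<\exp(t^{1/(90r)})$ for large $t$. So $\mathcal G_k^\pm$ is dense by Proposition \ref{prop:growth}.

The set $\mathcal R_k^\pm$ contains all elementary loops. Indeed, Dirichlet's theorem gives arbitrarily large $|t|$ with $\eu^{-\ii tT_0}=1+O(\nu)$ on $\KK_0$. Then \eqref{eq:explicit} and \eqref{eq:back}, with $\eps=0$, give $\|\Phi_t(\vec S_0)-\vec S_0\|_{H^k}\leq C\nu$.

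The intersection of all these sets is a dense $G_\delta$ set. It has the properties stated in Theorem \ref{thm:lower}, because each $H^s$ with $s>1/2$ embeds in some $C^\alpha$. The same argument in $H^r(\T;\Ss^2)$, with $\omega(t)=\exp(t^{1/(100r)})$, completes the proof of Theorem \ref{thm:finite}.
\end{proof}

\section{Extension to Target $\HH^2$ and to the Szeg\H{o} Equation} \label{sec:ext}

\subsection{The Hyperbolic Plane}
Let $\HH^2=\{\vec X\in\R^3:X_1^2-X_2^2-X_3^2=1,\ X_1>0\}$. The half-wave maps equation with this target \cite{GL1} is
\be \tag{HWM$_{\HH^2}$} \label{eq:hyp}
\pt_t\vec S=\diag(-1,1,1)\big(\vec S\wedge|\nabla|\vec S\big).
\ee
Norms of $\vec S$ are taken in $\R^3$. The new difficulty is that the target is not compact.

\begin{theorem}[Optimal Growth for Target $\HH^2$] \label{thm:hyp}
Theorems \ref{thm:upper}, \ref{thm:lower} and \ref{thm:finite} hold for \eqref{eq:hyp} on $\T$, with $\Ss^2$ replaced by $\HH^2$. Each of these solutions stays in a compact subset of $\HH^2$.
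\end{theorem}

\begin{proof}
We take $\kappa=-1$ and
$$
\Sb=\begin{pmatrix}S_1&-S_3-\ii S_2\\S_3-\ii S_2&-S_1\end{pmatrix}.
$$
Then \eqref{eq:hyp} becomes \eqref{eq:matrix}, and \eqref{eq:chart} is a global chart on the disc $|R|<1$. A bound for $\vec S$ keeps $|R|$ away from $1$. With isometries of $\HH^2$ in place of rotations, Lemmas \ref{lem:local}--\ref{lem:rank} hold with the same proofs. Elementary loops are dense, since an isometry moves $\vec S|_{z=1}$ to the origin. It remains to verify \eqref{eq:P} and the statement on $L_0$ that precedes it.

The matrix $W=\eb\Sb$ is positive definite, with determinant $1$ and trace $2S_1$. Let $L^2(W)$ carry the scalar product $\langle Wf,g\rangle$. The operator $WL=\Sb^*\eb\Pi\Sb-\eb\Pi$ is symmetric, so $L$ is self-adjoint on $L^2(W)$. For $f,g\in L^2_+$ we have $\langle WTf,g\rangle=\langle\eb Tf,Tg\rangle$, so $T$ is self-adjoint for the same scalar product. By \eqref{eq:U1}, $\UU(t)$ is unitary from $L^2(W_0)$ to $L^2(W(t))$. Thus \eqref{eq:P} follows once $\|\vec S(t)\|_{L^\infty}$ is bounded on $I$.

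Since $L(t)=\UU L_0\UU^{-1}$, the trace norm $\Lambda$ of $W^{1/2}LW^{-1/2}$ on $L^2$ is constant in time. This operator has a continuous kernel, whose value on the diagonal is $k(x)=-\ii W^{1/2}(\pt_x\Sb)W^{-1/2}$. Taking traces against continuous matrix functions of norm at most $1$, we get $\int_\T\|k(x)\|\,dx\leq2\pi\Lambda$. But $k(x)^2$ is the scalar $-(\pt_xS_1)^2+(\pt_xS_2)^2+(\pt_xS_3)^2$. So the hyperbolic length of the loop $\vec S(t)$ is at most $2\pi\Lambda$. The mean of $S_1$ is conserved, so the loop meets a fixed compact set. Hence it stays in a fixed compact set.

We have bounded $C_0$ in terms of the $L^\infty$ norm of the datum and the trace norm of its Lax operator. Both are controlled by the $H^r$ norm, as required in Section \ref{sec:upper}. For the data $\Sb_*$ of Section \ref{sec:lower} both are bounded uniformly in $N$, because $L-L_0$ has rank $O(N)$ and norm $O(\eps)$. So these two sections apply without change.
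\end{proof}

\subsection{The Cubic Szeg\H{o} Equation}
All functions are now scalar. The equation
\be \label{eq:szego}
\ii\pt_tu=\Pi(|u|^2u)
\ee
is globally well-posed in $H^s_+(\T)$ for $s\geq1/2$; see \cite{GG1}.

\begin{theorem}[Optimal Growth for the Szeg\H{o} Equation] \label{thm:szego}
Theorems \ref{thm:upper}, \ref{thm:lower} and \ref{thm:finite} hold for \eqref{eq:szego}, with data in $C^\infty(\T)\cap L^2_+$ and in $H^r_+$, respectively.
\end{theorem}

\begin{proof}
Let $H_uh=\Pi(u\bar h)$ and
$$
\mathsf H=H_u^2,\qquad\mathsf K=H_{Z^*u}^2=Z^*\mathsf HZ=\mathsf H-\langle\cdot,u\rangle u .
$$
Let $\UU$ be the unitary propagator of $-\ii\Pi|u|^2$ on $L^2_+$, so that $u(t)=\UU u_0$. The two Lax pairs of \eqref{eq:szego} (see \cite{GG2}) imply $\mathsf H(t)\,\UU=\UU\mathsf H_0$ and $\mathsf K(t)\,\UU=\UU\mathsf K_0$. We have $\Pi(|u|^2)=\mathsf H1$ and $[\Pi|u|^2,Z]=\mathsf HZ-Z\mathsf K$. Differentiating in time, we get $\UU^*1=\eu^{\ii t\mathsf H_0}1$ and $\UU^*Z\UU=\eu^{\ii t\mathsf H_0}Z\eu^{-\ii t\mathsf K_0}$. Consequently
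\begin{gather}
\UU z^n=\big(\eu^{-\ii t\mathsf H(t)}Z\eu^{\ii t\mathsf K(t)}\big)^n\eu^{-\ii t\mathsf H(t)}1, \label{eq:sz1}\\
\widehat u_m(t)=\big\langle(VZ^*)^m\eu^{-\ii t\mathsf H_0}u_0,1\big\rangle,\qquad V=\eu^{-\ii t\mathsf H_0}\eu^{\ii t\mathsf K_0}. \label{eq:sz2}
\end{gather}
The last identity is the explicit formula of \cite{GG2}.

{\em The upper bound.} The operators $\mathsf H(t)$ and $\mathsf K(t)$ are products of two Hankel matrices with conserved singular values. So they satisfy \eqref{eq:sn}. We apply the determinant estimate of Lemma \ref{lem:group} to $1-\mathsf H/\zeta$ and $1-\mathsf K/\zeta$, with $\zeta$ at distance $1/\tau$ from $[0,\|\mathsf H_0\|]$. This bounds the exponentials in \eqref{eq:sz1} on $H^{1/4}_+$ by $\exp(C\tau^{1/r}\log\tau)$. After enlarging the constant in $M$, we get \eqref{eq:low} with $k+1$ in place of the exponent $k$, and hence \eqref{eq:first} for
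$$
\Sigma=\UU^*Z^*\UU=\eu^{\ii t\mathsf K_0}Z^*\eu^{-\ii t\mathsf H_0}.
$$
Since $\mathsf H_0$ and $\mathsf K_0$ map $L^2_+$ to $H^{r-1}_+$, estimate \eqref{eq:E} holds with $A_m=Z^{*m}$. The rest of Section \ref{sec:upper}, with $f=u_0$, is unchanged.

{\em The lower bound.} The role of elementary data is played by the sums $u_0=\sum_{i=1}^dc_i/(1-p_iz)$ with $c_i\neq0$ and distinct $p_i$, $0<|p_i|<1$. They are dense. Both $H_{u_0}$ and $H_{Z^*u_0}$ have the range $\KK_0=\operatorname{span}\{1/(1-p_iz)\}=(\vartheta L^2_+)^\perp$, where $\vartheta$ is a finite Blaschke product with $\vartheta(0)\neq0$. Put $u_*=u_0+2\eps\bar zw$, which satisfies \eqref{eq:large}, and let $\mathsf H$, $\mathsf K$, $V$ refer to the datum $u_*$. Both $\mathsf H$ and $\mathsf K$ have the range $\KK=\KK_0\oplus\operatorname{span}\{\varphi_k\}$.

We have $\mathsf H=\Gamma\Gamma^*$ with $\Gamma=\Pi zu_*\Pi_-$, and $L=\Gamma-\Gamma^*$ satisfies \eqref{eq:Lexp} with $\kappa=1$ and without the vectors $e_1,e_2$. The same is true for $Z^*u_*$, with the same projection $Q_0$ on $L^2_+$. So Section \ref{sub:spec} applies twice. It gives $Q,\mu_j,\psi_j$ for $\mathsf H$ and $\widetilde Q,\widetilde\mu_j,\widetilde\psi_j$ for $\mathsf K$. We normalize the eigenvectors, which changes them by factors $1+O(\sqrt q)$. Then
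\be \label{eq:sz3}
\widetilde Q=Q+O(\eps),\qquad\widetilde\psi_j=\psi_j+O(N^7\lambda),\qquad\widetilde\mu_j=\mu_j+O(\eps^2\lambda).
\ee

We need $\mu_j-\widetilde\mu_j$ more precisely. Since $P_01=\overline{\vartheta(0)}\vartheta$ and $|\vartheta(1)|=1$, formula \eqref{eq:eigen} gives
$$
|\langle\psi_j,1\rangle|^2=4\lambda|\vartheta(0)|^2\big(|y_j(1)|^2+O(\sqrt q)\big)\neq0 .
$$
As $u_*=H_{u_*}1$, also $|\langle\psi_j,u_*\rangle|^2=\mu_j|\langle\psi_j,1\rangle|^2\neq0$. Consider the equation $(\mathsf H-\widetilde\mu_j)\widetilde\psi_j=\langle\widetilde\psi_j,u_*\rangle u_*$. If $\widetilde\mu_j=\mu_j$, pairing it with $\psi_j$ gives $\langle\widetilde\psi_j,u_*\rangle=0$. Then $\widetilde\psi_j$ is a multiple of $\psi_j$, which is a contradiction. So $\mathsf H-\widetilde\mu_j$ is invertible, and
$$
1=\langle(\mathsf H-\widetilde\mu_j)^{-1}u_*,u_*\rangle=\langle\mathsf H(\mathsf H-\widetilde\mu_j)^{-1}1,1\rangle=\|Q1\|^2+O(\eps^2)+\sum_{l=1}^N\frac{\mu_l|\langle\psi_l,1\rangle|^2}{\mu_l-\widetilde\mu_j}.
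$$
Here $\|Q1\|^2=1-|\vartheta(0)|^2+O(\eps)$, and the terms with $l\neq j$ add up to $O(N^8\lambda)$. Therefore
$$
\mu_j-\widetilde\mu_j=16\,\eps^2\lambda\big(|y_j(1)|^2+O(\sqrt q)\big).
$$

Let $\ell_0=\ell_0(\nu,2d)$ and $t=\pm\ell/(100\,\ell_0\eps^2\lambda)$. We choose $\ell\leq\ell_0$ by Dirichlet's theorem, so that $\eu^{\ii t\mathsf H}Q=Q+O(\nu)$ and $\eu^{\ii t\mathsf K}\widetilde Q=\widetilde Q+O(\nu)$. By the third inequality in \eqref{eq:G}, the numbers $\omega_j=\eu^{-\ii t(\mu_j-\widetilde\mu_j)}$ are at distance at least $c_\nu N^{-3}$ from each other. By \eqref{eq:sz3}, the unitary operator $V$ satisfies
$$
VQ=Q+O(\nu+\eps),\qquad(1-Q)VQ=O(\eps),\qquad\langle V\psi_l,\psi_j\rangle=\omega_j\delta_{jl}+O(N^7\lambda).
$$
Now put $\Sigma=VZ^*$. Then $\langle\Sigma\psi_l,\psi_j\rangle=\sum_k\langle V\psi_k,\psi_j\rangle m_{kl}+O(\eps)$. For $l=j$ this has modulus at most $|m_{jj}|+CN^8\lambda^2$. So \eqref{eq:tri} and \eqref{eq:m} give \eqref{eq:A} and \eqref{eq:B}. Also \eqref{eq:C} holds with $f=\eu^{-\ii t\mathsf H}u_*$ and $f_0=u_0$.

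By Lemma \ref{lem:dissolve} and \eqref{eq:sz2}, the solution with datum $u_*$ is at time $t$ within $C\nu+o(1)$ of $u_0$ in $H^r$. As $|t|\leq N^{80r+30}\leq N^{90r}$, Proposition \ref{prop:growth} holds for \eqref{eq:szego}. The recurrence of elementary data and the Baire argument are as before.
\end{proof}

\section{Summary and Conclusion}

For half-wave maps from the circle into $\Ss^2$ or $\HH^2$, and for the cubic Szeg\H{o} equation, the Sobolev norms of smooth solutions are bounded by $\exp(|t|^{o(1)})$. Every prescribed rate of this form is exceeded by generic solutions along a sequence of times. Both statements reflect one quantity, namely the number of singular values of the Lax operator that exceed a fixed negative power of $|t|$. This number governs the resolvent bound in Lemma \ref{lem:group}, and it is essentially the number of scales in the towers of Section \ref{sec:lower}. For data in $H^r$ we have shown that the exponent of the stretched exponential growth lies between $1/(100r)$ and $4/r$. Its exact value remains open, and so does the optimal rate for real analytic data.

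\end{document}
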